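\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\m}{\mathbb}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\pol}{pol}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\PSL}{PSL}

\begin{document}

\title[Algebraic relations of second order equations]{Algebraic relations between solutions of second order differential equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the algebraic relations between generic solutions of an arbitrary irreducible second order algebraic differential equation. Unless the equation is of Picard type, there is a canonical finite-to-one rational substitution after which distinct generic solutions are algebraically independent, together with their derivatives. The Painlev\'e property is not assumed.

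In model theoretic terms, we settle the order two case of the $\omega$-categoricity problem for differentially closed fields. In a geometrically trivial strongly minimal set of order two, a generic point is interalgebraic with only finitely many others. Such a set is therefore $\omega$-categorical exactly when it has finitely many algebraic points. We show by an explicit example that this last condition can fail.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and notation}

Distinct solutions of the first Painlev\'e equation are algebraically independent over $\m C(t)$, together with their derivatives \cite{Nis}. The same holds in the other five families when the parameters are generic \cite{NP14,Nag}. Freitag and Nagloo \cite{FN} asked how far this extends to generic solutions with arbitrary parameters, and whether all the remaining relations come from B\"acklund transformations. The arguments in these papers use the explicit form of the equations, or the lists of their algebraic and Riccati solutions. We show that an independence theorem of this kind holds for every irreducible equation of order two.

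Let $K$ be an algebraically closed differential field of characteristic zero. Consider an equation $P(y,y',y'')=0$, where $P$ is an irreducible polynomial over $K$ involving $y''$. A solution $y$ is \emph{generic} if $\td(K\langle y\rangle/K)=2$. The equation is \emph{irreducible} if, over each differential field extending $K$, a generic solution is either algebraic or still generic. It is of \emph{Picard type} if its generic type is nonorthogonal to the Manin kernel of an elliptic curve. The model for this case is $P_{VI}(0,0,0,\frac12)$, whose solutions are related by an addition law.

\begin{thm}\label{indep}
Suppose that $P=0$ is irreducible and not of Picard type. There is a function $\rho\in K(y,y',y'')$, finite-to-one on generic solutions, such that any generic solutions $y_1,\dots,y_n$ satisfy
\[
\td\big(K\langle y_1,\dots,y_n\rangle/K\big)=2\cdot\#\{\rho(y_1),\dots,\rho(y_n)\}.
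\]
Call $K\langle\rho(y)\rangle$ the \emph{core} of the equation. Two such equations have algebraically dependent generic solutions if and only if their cores are isomorphic as differential fields over $K$. The isomorphism is then unique, and two generic solutions are dependent exactly when their values of $\rho$ correspond under it.
\end{thm}

Thus every algebraic relation between generic solutions comes from the substitution $\rho$ and from a unique birational B\"acklund transformation.

\subsection{Model-theoretic and differential algebraic notions}
We work in a saturated differentially closed field $(\mc U,\delta)$, and use \cite{GST} as a reference for stability theory. The \emph{order} of a tuple $a$ over $K$ is $\td(K\langle a\rangle/K)$. Let $Y$ be a strongly minimal set over $K$. Its points outside $K$ are called generic. They realize a single type, whose order is the order of $Y$.

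\begin{defn}
The set $Y$ is \emph{geometrically trivial} if pairwise independent generic points of $Y$ are independent. It is \emph{$\omega$-categorical} if $Y$ has finitely many points in $L^{alg}$ for every finitely generated differential field extension $L$ of $K$.
\end{defn}

\begin{fact}[{\cite{HS}; see \cite[Fact 4.1]{LM}}]\label{tri}
A strongly minimal set over $K$ is geometrically trivial, or nonorthogonal to the constants, or nonorthogonal to the Manin kernel of a simple abelian variety over $K$ which does not descend to the constants.
\end{fact}

In order two the second case cannot occur, and in the third case the abelian variety is an elliptic curve. It is the trivial case that has lacked a general description. Our main theorem is the following.

\begin{thm}\label{main}
Let $Y$ be a geometrically trivial strongly minimal set of order two over $K$, and let $a\in Y$ be generic. Then only finitely many generic points of $Y$ lie in $K\langle a\rangle^{alg}$. Hence $Y$ is $\omega$-categorical if and only if it has finitely many points in $K$.
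\end{thm}

The condition on algebraic points cannot be omitted.

\begin{thm}\label{example}
Over $\m C(x)^{alg}$, with $t'=dt/dx$, the generic type of
\begin{multline}\label{hodo}
t''=-\frac12\Big(\frac1x+\frac1{x-1}+\frac1{x-t}\Big)t'+\Big(\frac1t+\frac1{t-1}+\frac1{x-t}\Big)(t')^2\\
-\frac{x(x-1)}{2t(t-1)(x-t)}(t')^3
\end{multline}
is strongly minimal and geometrically trivial, and every formula in it has infinitely many algebraic solutions.
\end{thm}

\subsection{Previous results and a summary of the proof}
It was long conjectured that all trivial strongly minimal sets in $\mc U$ are $\omega$-categorical; the question is usually attributed to Lascar. Hrushovski \cite{Hr} proved this in order one, using Jouanolou's theorem on invariant hypersurfaces (see also \cite{HI,FM}). Freitag and Scanlon \cite{FS} refuted it in order three. For their example, the equation of the $j$-function, each generic solution has an infinite Hecke orbit. So Theorem \ref{main} is false in order three, and \cite{CFN} gives further examples.

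To our knowledge, in order two the conclusion of Theorem \ref{main} was known only for special equations. Besides the papers already cited, see \cite{NP17} for generic Painlev\'e equations, \cite[Section 8]{FN} for the degenerate third equation, and \cite{EN} for recent work on the second family. Hrushovski's method does not apply in order two, because the relations to be counted have codimension two.

We regard the relations as elements of a locally compact group $G$, in the manner of \cite{PS}, and we must show that $G$ is compact. The main new step is in Section \ref{initial}. A solution may have movable branch points, and going around one of them may produce an algebraically dependent solution. We show that all such monodromy generates a compact normal subgroup of $G$. Dividing by it gives an open surface on which every relation is an \'etale correspondence. This surface takes the place of Okamoto's space of initial conditions \cite{Ok}.

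Section \ref{poles} contains the reduction of singularities needed for this step. It adapts the methods of Seidenberg \cite{Sei68} and Cano \cite{Cano}; compare \cite{McP}. Section \ref{pencils} shows that a noncompact $G$ preserves no pencil of curves on the surface. Sections \ref{general} and \ref{rest} reach a contradiction for each value of the logarithmic Kodaira dimension. Our use of isometry groups in Section \ref{general} is modelled on \cite{Nad,FW}, and the affine structure on a polar curve is familiar from \cite{GR}. Section \ref{picard} proves Theorem \ref{example}.

\section{The group of relations}\label{group}

Let $Y$ and $a$ be as in Theorem \ref{main}. Triviality has the following standard consequence.
\begin{equation}\label{descent}
\text{If $b,c\in Y$ are generic over $L\supseteq K$ and $c\in L\langle b\rangle^{alg}$, then $c\in K\langle b\rangle^{alg}$.}
\end{equation}
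So the number of points counted in the theorem does not depend on $K$. We may therefore assume that $K$ has the cardinality of the continuum, and we identify its underlying field with $\m C$. Varieties over $K$ are then complex varieties. Only $K$-linear objects will be treated analytically.

Put $\Omega=K\langle a\rangle^{alg}$, and let $G$ be the group of differential automorphisms of $\Omega$ over $K$, with the topology of pointwise convergence. A \emph{level} is a differential subfield $F\supseteq K$ of $\Omega$ which is finitely generated as a field over $K$ and satisfies $F^{alg}=\Omega$. Each level is the function field of a surface. The groups $G_F=\mathrm{Gal}(\Omega/F)$ are exactly the compact open subgroups of $G$. The generic points of $Y$ in $\Omega$ form the orbit $Ga$, so Theorem \ref{main} says that $G$ is compact.

\emph{From now until the end of the proof of Proposition \ref{last}, we assume that $G$ is not compact.}

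A curve on a model of a level is \emph{invariant} if $\delta$ preserves both its local ring and the maximal ideal of that ring.

\begin{lem}\label{basic}
\begin{enumerate}
\item Every $z\in\Omega\setminus K$ has order two, and has an infinite orbit under each subgroup of finite index in $G$.
\item Let an algebraic group $H$ act faithfully on an irreducible variety of positive dimension over $K$, and let $b$ be a Zariski generic point with coordinates in $\Omega$. Then $hb\in Gb$ for only finitely many $h\in H(K)$.
\item On a normal proper surface whose function field is a level, $\delta$ has a pole along some curve. The surface may be an algebraic space.
\item A model of a level has only finitely many invariant curves.
\end{enumerate}
\end{lem}

\begin{proof}
A tuple from $\Omega$ which is not in $K$ is interalgebraic with $a$. So it generates a level, its stabilizer is compact, and its type is strongly minimal and trivial. This gives (1).

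(2) Let $\psi$ be a strongly minimal formula in the type of $b$. The set of $h\in H(\mc U)$ such that $\psi(hy)$ holds for generic $y$ is definable over $K$. If it is infinite, it contains some $h\notin H(K)$ independent from $b$. Then $hb$ is in $\Omega$ by \eqref{descent}. Let $h'\ne h$ be an independent conjugate of $h$ over $\Omega$. We have $h'b=hb$, while $b$ is Zariski generic over $K(h,h')$. This contradicts faithfulness.

(3) Otherwise $\delta$ preserves all local rings, by normality. It then preserves the ideal of each singular point, and so extends to the blow-up and to its normalization \cite{Sei66}. Zariski's resolution gives a smooth projective model on which $\delta$ is regular. By Buium's theorem \cite{Bu}, a projective variety with a regular derivation becomes isomorphic over $\mc U$ to one defined over the constants, with its trivial derivation. Then $Y$ is nonorthogonal to the constants, which is false.

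(4) There is an affine open set on which $\delta$ is regular and whose solutions in $\mc U$ form a strongly minimal set. An invariant curve meeting this open set would cut out an infinite and coinfinite subset.
\end{proof}

The next statement is a topological form of Dicman's lemma, due to U\v sakov and Wang \cite{Wa}. We include the proof.

\begin{lem}\label{dicman}
Let $U$ be a compact open subgroup of a topological group. Let $S$ be a union of subgroups which is invariant under conjugation and is contained in a compact set. Then $\langle S\rangle U$ is a compact open subgroup.
\end{lem}

\begin{proof}
Choose a finite $\Sigma\subseteq S$ with $SU=\Sigma U$. Since $US=SU$, we have $S^\ell U=\Sigma^\ell U$ for all $\ell$. If $\ell>|\Sigma|$, a word in $\Sigma^\ell$ repeats a letter $s$. The identity $sws=s^2(s^{-1}ws)$ shows that the word lies in $S^{\ell-1}$. So $\langle S\rangle U=\Sigma^{|\Sigma|}U$.
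\end{proof}

We also record two properties of the upper half plane $\m H$.

\begin{lem}\label{psl}
A subalgebra of $\mf{sl}_2(\m R)$ normalized by a lattice is zero or everything. No meromorphic affine connection on $\m H$ is invariant under $\PSL_2(\m R)$.
\end{lem}

\begin{proof}
Lattices are Zariski dense. The vector fields preserving an affine connection solve a linear equation of order two, while $\mf{sl}_2(\m R)$ spans a complex space of dimension three.
\end{proof}

\section{Poles of the derivation}\label{poles}

A \emph{divisor} of a level $F$ is the valuation attached to a curve $E$ on some smooth model of $F$. Choose a uniformizer $x$, and an element $y\in\mc O_E$ with transcendental residue. Let $\delta_K$ be the derivation which agrees with $\delta$ on $K$ and kills $x$ and $y$. Then
\[
\delta=\delta_K+\frac{\delta x}{x}\,x\partial_x+(\delta y)\,\partial_y .
\]
None of $\delta_K$, $x\partial_x$, $\partial_y$ decreases the order along $E$, or along a divisor above $E$ in a larger level. Put
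\[
\mu(E)=\max\{0,\,-\ord_E(\delta x/x),\,-\ord_E(\delta y)\}.
\]
This is the least $\mu\ge0$ such that $\ord_E(\delta f)\ge\ord_E(f)-\mu$ for all $f$. Let $\pol(E)$ be the least $k\ge0$ such that $\ord_E(\delta f)\ge-k$ for all $f\in\mc O_E$.

\begin{defn}
The divisor $E$ is \emph{transverse} if $\ord_E(\delta x/x)<\min\{0,\ord_E(\delta y)\}$. It is \emph{ordinary} if it is transverse and $\mu(E)=1$.
\end{defn}

So $E$ is ordinary exactly when it is neither a pole of $\delta$ nor invariant. Transverse divisors with $\mu>1$ correspond to movable branch points. The formula for $\delta$ gives the following.
\begin{enumerate}
\item[(D1)] We have $\pol(E)=\mu(E)-1$ if $E$ is transverse, and $\pol(E)=\mu(E)$ otherwise.
\item[(D2)] If $E'$ lies above $E$ with ramification index $e$, then $\mu(E')=e\mu(E)$, and $E'$ is transverse if and only if $E$ is.
\item[(D3)] Let $E$ be transverse and $\ord_E f\ne0$. Then $\ord_E(\delta f)=\ord_E(f)-\mu(E)$. For every $h\ne0$, the quotient $(\delta h/h)/(\delta f/f)$ lies in $\mc O_E$ and has residue $\ord_E(h)/\ord_E(f)$.
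\end{enumerate}
For a smooth projective model $X$, let $P_X=\sum_{E\subset X}\pol(E)E$.

\begin{prop}\label{resolution}
Let $F$ be a level.
\begin{enumerate}
\item Only finitely many transverse divisors are exceptional over a given smooth projective model of $F$.
\item There is a smooth projective model $X$ such that $P_{X'}-f^*P_X$ is effective and exceptional for every smooth projective model $f:X'\to X$.
\end{enumerate}
\end{prop}

The proof uses two lemmas. Take a smooth projective model and a simple normal crossing divisor $D$ containing the poles of $\delta$. Whenever we blow up a point of $D$, we replace $D$ by its reduced preimage. At a point $o\in D$, choose coordinates in which $D$ is $x=0$ (a \emph{free} point) or $xy=0$ (a \emph{corner}). Let $g$ be the monomial defining $\sum_{E\subset D}\mu(E)E$, and write
\[
\vartheta=g\delta=g\delta_K+a\,x\partial_x+b\,\partial_y .
\]
Here $a$ and $b$ are regular at $o$, and $y$ divides $b$ at a corner. Put
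\[
m(o)=\min\{\ord_y g(0,y)+1,\ \ord_y a(0,y)+1,\ \ord_y b(0,y)\}.
\]
At a free point this is finite and independent of the coordinates. Call $o$ \emph{elementary} if $m(o)\le1$. A corner is elementary exactly when $(g,a,b/y)$ is the unit ideal. All but finitely many points of $D$ are elementary.

\begin{lem}\label{elementary}
After finitely many blow-ups, every point of $D$ is elementary.
\end{lem}

\begin{proof}
At $o$, put $\xi=\delta x/x$ and $\eta=\delta y/y$. Let $\Pi$ be the Newton polygon of the triple $(1,\xi,\eta)$, with exponents $(i,j)$ for $x^iy^j$. Blow up crossing points of the total transform of $xy=0$ until the corresponding subdivision of the quadrant contains the normals to all sides of $\Pi$.

A monomial change of coordinates acts on $(\xi,\eta)$ by a unimodular matrix. So at each new crossing point, one of $1,\xi,\eta$, computed in the new coordinates, divides the other two. Hence these points are elementary. This includes the point on the strict transform of $y=0$ when $o$ is free, since there $\xi$ has no pole and $\eta$ has at most a simple pole along that curve. In particular we may assume that all corners are elementary.

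Now let $o$ be free, with $m=m(o)\ge2$ and $g=x^\mu$. The upper left vertex of $\Pi$ is $(-\mu,m-1)$. The exponents of $\eta$ have $j\ge-1$, and those of $1$ and $\xi$ have $j\ge0$.

Consider an exceptional curve $E'$ along which $x$ and $y$ have coprime orders $p$ and $q$. It has the coordinate $u=y^p/x^q$. Let $o'\in E'$ be given by $u=c\in K^*$. If $\mu(E')=0$, then $o'$ is elementary. Otherwise let $\ell$ be the lattice length of the face of $\Pi$ with normal $(p,q)$, so that the face has height $p\ell$. Up to a common monomial, the parts of $\xi$ and $\eta$ on this face are polynomials $A(u)$ and $B(u)$ of degree at most $\ell$. Since $\delta u/u=p\eta-q\xi$,
\[
m(o')=\min\{\ord_c A+1,\ \ord_c(pB-qA)\}.
\]
If $pB\ne qA$, this gives $m(o')\le\ell\le m/p$. If $pB=qA$, the face lies in $j\ge0$, and so $m(o')\le\ell+1\le(m-1)/p+1$.

In both cases $m(o')\le m$. Equality forces $p=1$ and forces the face to contain $(-\mu,m-1)$. Then $\mu(E')=\mu-q(m-1)<\mu$. We conclude by lexicographic induction on $(m,\mu)$.
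\end{proof}

\begin{lem}\label{local}
Let $o$ be an elementary point of $D$, or a point outside $D$, where we put $g=1$.
\begin{enumerate}
\item Every divisor $E$ centered at $o$ has $\mu(E)\ge\ord_E g$.
\item At most one transverse divisor is centered at $o$. If there is one, then $g(o)=b(o)=0$ and $a(o)b_y(o)\ne0$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $v=\ord_E$, and let $\mf m$ be the maximal ideal at $o$. Recall that $v$ is bounded on $\mf m\setminus\mf m^2$, by the log discrepancy of $E$.

(1) We may assume $g(o)=0$. We need $f\ne0$ with $v(\vartheta f)\le v(f)$. If $b(o)\ne0$, take $f=y$. Otherwise $\vartheta$ induces a $K$-linear map of $\mf m/\mf m^2$, whose eigenvalues $a(o)$ and $b_y(o)$ are not both zero. So there is $h$ with $\vartheta^kh\in\mf m\setminus\mf m^2$ for all $k$. By boundedness, some $f=\vartheta^kh$ will do.

(2) Let $E$ be transverse and centered at $o$. Suppose first that $g(o)\ne0$, so that $\delta$ preserves the local ring at $o$. Let $f,h$ in this ring have the same positive value. By (D3), passing to $\delta f,\delta h$ lowers the value and does not change the residue of the quotient. After finitely many steps we reach two units, so that residue is in $K$. Then the residue field of $E$ is $K$, which is absurd. So $g(o)=0$.

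Write $b=b_0(x)+yb_1(x,y)$ in the completion. At a corner $b_0=0$. At a free point, choose $y$ with $v(y)$ maximal. Put $\lambda=v(y)/v(x)$. By (D3), $b/y$ has residue $\lambda a(o)$. So $b_0/y$ has residue $\lambda a(o)-b_y(o)\in K$. If this were nonzero, we could increase $v(y)$ by subtracting a multiple of a power of $x$ from $y$. Therefore
\[
\ord_x b_0>\lambda,\qquad b_y(o)=\lambda a(o).
\]
As $o$ is elementary, $a(o)\ne0$. This proves the second assertion, and shows that $\lambda$ depends only on $o$.

Let $E_o$ be the monomial divisor with weights proportional to $(1,\lambda)$. It too depends only on $o$. Indeed, if $o$ is free and a second coordinate vanishes on $y=cx^k+\cdots$, with $c\ne0$ and $k<\lambda$, then its function $b_0$ is a unit times $(\lambda-k)a(o)cx^k$. Such a coordinate violates $\ord_xb_0>\lambda$.

Along $E_o$, the functions $g\xi$ and $g\eta$ restrict to the constants $a(o)$ and $\lambda a(o)$. So at each point of $E_o$ with $u\in K^*$, the new coefficient $a$ is a unit and the new coefficient $b$ vanishes on $E_o$. By the second assertion, no transverse divisor is centered at such a point. Hence $E=E_o$.
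\end{proof}

\begin{proof}[Proof of Proposition \ref{resolution}]
Pass to a model as in Lemma \ref{elementary}. Only finitely many points satisfy the condition in Lemma \ref{local}(2), which proves (1). For (2), blow up until all transverse divisors appear on the model, and then apply Lemma \ref{elementary} again. A divisor $E$ which is exceptional over the resulting $X$ is not transverse. So $\pol(E)=\mu(E)\ge\ord_Eg\ge\ord_EP_X$.
\end{proof}

\section{A space of initial conditions}\label{initial}

\begin{prop}\label{space}
There is a $G$-stable subfield $\Omega^{nr}\subseteq\Omega$, containing a level, such that each level $F\subseteq\Omega^{nr}$ has the following properties.
\begin{enumerate}
\item There is a smooth quasi-projective model $V_F$ whose curves are exactly the ordinary divisors of $F$.
\item A finite extension $F'$ of $F$ lies in $\Omega^{nr}$ if and only if the normalization of $V_F$ in $F'$ is \'etale over $V_F$. In that case the normalization can be taken as $V_{F'}$.
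\end{enumerate}
\end{prop}

\begin{proof}
Part (1) holds for every level. Take a smooth projective model on which all transverse divisors appear. Remove the poles of $\delta$ and the invariant curves, which are finite in number by Lemma \ref{basic}(4).

Call a valuation $v$ of $\Omega$ \emph{admissible} if its restriction to some level is an ordinary divisor. Let $I_v$ be the group of those $\sigma\in G$ which preserve the valuation ring of $v$ and act trivially on its residue field.

\emph{If $v$ restricts to an ordinary divisor $E$ of $F$, then $I_v\subseteq G_F$.} To see this, let $\sigma\in I_v$ and $f\in\mc O_E$, and put $h=\sigma f-f$. All $\delta^kf$ lie in $\mc O_E$, so $v(\delta^kh)>0$ for all $k$. If $h\ne0$, then (D2) and (D3) show that each differentiation lowers the value by the same positive amount. This is impossible, so $\sigma f=f$.

Thus $I_v$ is the usual inertia group of $v$ over any level on which $v$ is ordinary. In particular it is compact. Conversely, suppose that $v$ is ordinary on $F_1$ and that $I_v\subseteq G_F$. Then $FF_1/F_1$ is unramified at $v$. By (D2), $v$ is ordinary on $FF_1$, and hence on $F$.

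Let $S$ be the union of the groups $I_v$ for admissible $v$. It is invariant under conjugation in $G$. Fix a level $F$. By Proposition \ref{resolution}(1), only finitely many transverse divisors of $F$ are not ordinary. The valuations of $\Omega$ above a given divisor are conjugate under $G_F$. Hence there are admissible $v_1,\dots,v_k$ with
\[
S\subseteq G_F\cup G_FI_{v_1}G_F\cup\dots\cup G_FI_{v_k}G_F .
\]
The right side is compact. By Lemma \ref{dicman}, $S$ lies in a compact open subgroup.

Let $\Omega^{nr}$ be the fixed field of $S$. It is $G$-stable and contains a level. By the above, a level lies in $\Omega^{nr}$ if and only if every admissible valuation is ordinary on it. Now (2) follows from (D2) and purity of the branch locus.
\end{proof}

We call the levels in $\Omega^{nr}$ \emph{unramified}. The surface $V_F$ is unique up to finite sets. Its logarithmic forms and pluricanonical forms are those which are regular along the ordinary divisors and have at most logarithmic poles along all divisors. So $\sigma\in G$ carries the logarithmic forms of $V_F$ to those of $V_{\sigma F}$. The logarithmic Kodaira dimension $\bar\kappa$ of $V_F$ is the same for all unramified $F$, since it is invariant under finite \'etale covers.

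\section{Invariant pencils}\label{pencils}

A \emph{pencil} is an algebraically closed subfield of $\Omega$ of transcendence degree one over $K$. It is not required to be a differential field.

\begin{prop}\label{nopencil}
No pencil is stable under $G$.
\end{prop}

We begin with a statement about curves. By an affine connection on a pencil $\Omega_1$ we mean a $K$-linear connection on $\Omega^1_{\Omega_1/K}$.

\begin{lem}\label{curve}
Let $\nabla$ be an affine connection on $\Omega_1$, and suppose that the group $\mc B=\Aut(\Omega_1/K,\nabla)$ is not compact. Then there are a connected one-dimensional algebraic group $A$ and a point $z\in A(\Omega_1)\setminus A(K)$ with the following property. Each $\sigma\in\mc B$ satisfies $n\sigma(z)=\psi(z)+c$ for some $n\ge1$, $\psi\in\mathrm{End}(A)$ and $c\in A(K)$.
\end{lem}

\begin{proof}
Call a place $v$ of $\Omega_1$ admissible if $\nabla$ is defined and regular at $v$ on some function field $k$ with $k^{alg}=\Omega_1$. Then $k$ has a formal uniformizer $s$ at $v$ with $\nabla ds=0$. In the completion of $\Omega_1$, the element $s$ is determined by $v$ up to a constant factor. The inertia group $I_v$ of $v$ over $k$ consists of the elements of $\mc B$ which fix $v$ and $s$, so it does not depend on $k$.

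On a given $k$, the connection has finitely many poles. As in Proposition \ref{space}, Lemma \ref{dicman} puts all the groups $I_v$ in one compact open subgroup $\mathrm{Gal}(\Omega_1/k_0)$ of $\mc B$. Let $C$ be the orbifold curve whose points are the places of $k_0$ below admissible places, with the charts $s$. Then $\nabla$ is holomorphic on $C$, and each $\sigma\in\mc B$ defines a finite \'etale correspondence of $C$ preserving $\nabla$. There are infinitely many such correspondences.

If $C$ were hyperbolic, the stabilizer of $\nabla$ in $\PSL_2(\m R)$ would be a closed subgroup containing a lattice with infinite index. It would be nondiscrete, contrary to Lemma \ref{psl}. If $C$ is compact, its Euler characteristic is zero, because it carries a holomorphic affine connection. So in all cases $C$ has a finite \'etale cover $A$ which is $\m G_a$, $\m G_m$ or an elliptic curve. The correspondences lift to affine maps of the universal cover $\m C$ which commensurate the group of periods. This gives the stated relations.
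\end{proof}

\begin{proof}[Proof of Proposition \ref{nopencil}]
Suppose that $\Omega_1$ is stable, and take $x\in\Omega_1\setminus K$. Then $u=\delta x$ is transcendental over $\Omega_1$. For $\sigma\in G$, put $\phi=\sigma x\in\Omega_1$. We have
\[
\sigma u\in\phi_xu+\Omega_1,\qquad \sigma(\delta u)\in\phi_x\delta u+\phi_{xx}u^2+\Omega_1u+\Omega_1 .
\]
So $G$ preserves $\Omega_1(u)$, its place $u=\infty$, and its finite extension $\Omega_1(u,\delta u)$. A subgroup $G'$ of finite index fixes a place $w$ of this extension above $u=\infty$. Normalize $w$ by $w(u)=-1$. Its residue field is $\Omega_1$.

If $w(\delta u)\ge-2$, the residue $c$ of $\delta u/u^2$ satisfies $\sigma(c)\phi_x^2=c\phi_x+\phi_{xx}$ for $\sigma\in G'$. This says that $G'$ preserves the connection $\nabla dx=c\,dx\otimes dx$. If $w(\delta u)=-i/j<-2$, let $c\ne0$ be the residue of $(\delta u)^j/u^i$. Then $G'$ preserves $c\,(dx)^{i-j}$, and hence the connection for which this differential is horizontal. In both cases Lemma \ref{curve} applies, by Lemma \ref{basic}(1). Let $A$ and $z$ be as given there.

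Let $\ell:A\to\m G_a$ be the identity if $A=\m G_a$, the logarithmic derivative if $A$ is $\m G_m$ or an elliptic curve with constant $j$-invariant, and the Manin map otherwise \cite{Mar}. Each endomorphism of $A$ multiplies $\ell$ by a scalar. So $G'$ acts on $\ell(z)$ by affine maps over $K$. Parts (1) and (2) of Lemma \ref{basic} give $\ell(z)\in K$.

Since $z$ has order two, $\ell$ is the Manin map, and $z$ is a generic point of a coset of a strongly minimal group. For independent conjugates $z_1,z_2,z_3$ of $z$, the four points $z_1,z_2,z_3,z_1-z_2+z_3$ are pairwise independent but dependent. This contradicts triviality.
\end{proof}

\section{Surfaces of log general type}\label{general}

\begin{prop}\label{notgeneral}
We have $\bar\kappa\ne2$.
\end{prop}

We use the terminology of \cite{KM} and the following theorem.

\begin{fact}[\cite{KNS,Ko}]\label{KE}
Let $(X,\Delta)$ be a projective log canonical surface, with $\Delta=\sum(1-1/m_i)D_i$ and $m_i\in\{2,3,\dots,\infty\}$. Suppose that $K_X+\Delta$ is ample. The locus where the pair is klt is an orbifold, with index $m_i$ along $D_i$. It carries a complete K\"ahler metric $\omega$ of finite volume with $\mathrm{Ric}\,\omega=-\omega$.
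\end{fact}

\begin{proof}[Proof of Proposition \ref{notgeneral}]
Suppose that $\bar\kappa=2$. We construct a $G$-stable pencil.

{\bf Step 1: an orbifold.} For an unramified level $F$, let $(X_F,D_F)$ be the log canonical model of $V_F$. The components of $D_F$ are the curves of $X_F$ which are not ordinary. If $F\subseteq F'$ are unramified, then $X_{F'}\to X_F$ is finite and $K_{X_F}+D_F$ pulls back to $K_{X_{F'}}+D_{F'}$. Put $B_F=\sum_{E\subset D_F}\mu(E)E$. By (D2), $B_F$ pulls back to $B_{F'}$. By Lemma \ref{basic}(3), $B_F\ne0$.

Fix $F$, and write $X,D,B$ for these objects. The surface $X$ has quotient singularities along $D$, so $B$ is $\m Q$-Cartier. For a large and sufficiently divisible integer $r$, Fact \ref{KE} applies to $\Delta=D-B/r$. Let $(O,\omega)$ be the resulting orbifold. It has index $r/\mu(E)$ along each component $E$ of $B$.

{\bf Step 2: the relations are isometries.} Let $\sigma\in G$ and $Z=X_{F\cdot\sigma F}$. There are finite maps $p_1,p_2:Z\to X$, induced by the inclusion of $F$ and by $\sigma$. The two pullbacks of $K_X+D$ agree, as do those of $B$. By \cite[Proposition 5.20]{KM}, $p_1^{-1}(O)=p_2^{-1}(O)$.

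The volume form $\omega^2$ defines a continuous metric on $K_X+\Delta$ over $O$. So $f=\log(p_2^*\omega^2/p_1^*\omega^2)$ is continuous on $p_1^{-1}(O)$. Outside a proper algebraic subset,
\[
i\partial\bar\partial f=p_2^*\omega-p_1^*\omega .
\]
Taking the trace with respect to $p_1^*\omega$ and using the inequality of the means gives $\triangle f\ge2e^{f/2}-2$.

Let $u$ be the continuous function on $O$ obtained by taking the maximum of $f$ on the fibers of $p_1$. Proper analytic sets are polar, so $\triangle u\ge2e^{u/2}-2$ holds weakly in every chart. The maximum principle of Calabi and Cheng--Yau \cite{Cal,CY} gives $u\le0$.\footnote{Let $d$ be the distance from a given point, and let $c>0$. By Laplacian comparison, which is valid on complete orbifolds, $c+4\log\big(R^2/(R^2-d^2)\big)$ is a supersolution on the ball of radius $R$ once $R$ is large. So $u\le c$ at the center.} By symmetry $f=0$, and hence $p_1^*\omega=p_2^*\omega$.

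Let $M$ be the orbifold universal cover of $O$, with deck group $\Gamma$. It is complete, simply connected and real analytic. So a germ of $p_2\circ p_1^{-1}$ continues to a holomorphic isometry of $M$. Let $\tilde F$ be the algebraic closure of $F$ in the field of meromorphic functions on $M$, and embed it in $\Omega$ over $F$. Let $\Lambda\supseteq\Gamma$ be the group of holomorphic isometries of $M$ which induce differential automorphisms of $\tilde F$. Each element of $\Lambda$ is a branch of one of the correspondences $Z$, and we have just seen that every double coset $G_F\sigma G_F$ arises in this way. Hence $[\Lambda:\Gamma]$ is infinite.

The isometry group of $M$ is a Lie group acting properly. Since $O$ has finite volume, $\Lambda$ is not discrete. Let $H\ne1$ be the identity component of its closure $\bar\Lambda$.

{\bf Step 3: the action along a pole.} Let $B^*$ be the set of points of $B$ at which $(X,D)$ is plt. Its preimage in $M$ is preserved by $\Lambda$, again by \cite[Proposition 5.20]{KM}. The omitted points of $B$ are finite in number, so $\bar\Lambda$ preserves this preimage too.

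Fix a component $E$ of $B$, and give $E^*=E\cap B^*$ the orbifold structure induced from $O$. By adjunction, its Euler characteristic is $-(K_X+D)\cdot E<0$. Let $\tilde E$ be a connected component of its preimage in $M$, and let $\Lambda_E$ be the stabilizer of $\tilde E$ in $\bar\Lambda$. Then $H\subseteq\Lambda_E$, and $\tilde E\to E^*$ is a Galois covering of orbifolds.

In a chart at a general point, where $\tilde E$ is $x=0$, the leading part of $\delta$ is
\[
\delta_0=x^{-r}\big(\alpha(y)\,x\partial_x+\beta(y)\,\partial_y\big)\ne0 .
\]
This is a $\m C$-linear meromorphic vector field on the normal bundle of $\tilde E$. It is preserved by the elements of $\Lambda$ which stabilize $\tilde E$, and so by $\Lambda_E$. An element of $\Lambda_E$ which fixes $\tilde E$ pointwise therefore acts on the normal bundle by an $r$-th root of unity. An isometry is determined by its first jet, so $\Lambda_E\to\Aut(\tilde E)$ has finite kernel.

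Write $E^*=\m H/\Pi$ and $\tilde E=\m H/\Pi'$, where $\Pi'$ is normal in the lattice $\Pi$. The Lie algebra $\mf h$ of $H$ lifts to a nonzero subalgebra of $\mf{sl}_2(\m R)$, normalized by $\Pi$ and centralized by $\Pi'$. By Lemma \ref{psl}, $\mf h=\mf{sl}_2(\m R)$ and $\Pi'=1$. So $\tilde E=\m H$, and $H\to\PSL_2(\m R)$ is a finite covering. It follows that $H$ has finite index in $\Lambda_E$, and that $\Gamma\cap H$ maps onto a lattice of $\PSL_2(\m R)$.

If $\beta\ne0$, the time along a trajectory of $\delta_0$ is a local coordinate on $\tilde E$. By homogeneity it is well defined up to affine changes. This gives an $H$-invariant meromorphic affine connection, contrary to Lemma \ref{psl}. So $\beta=0$, and $\delta_0$ is an invariant meromorphic section of the $r$-th power of the normal bundle.

{\bf Step 4: the pencil.} Let $T\subset H$ be the circle fixing a general point of $\tilde E$. It rotates $\tilde E$. Since it preserves $\delta_0$, it acts trivially on the normal line. So its fixed locus contains a small curve $\Sigma$ transverse to $\tilde E$.

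At a point of $\Sigma$, the tangent plane to the $H$-orbit is the complex line on which $T$ acts nontrivially. The set $H\Sigma$ has nonempty interior. Therefore the holomorphic vector fields in $\mf h_{\m C}=\mf h\otimes\m C$ are pointwise collinear on an open set, and so on all of $M$.

Stabilizers in $H$ are compact, hence of dimension at most one. It follows that at each point the vector fields vanishing there form a two-dimensional subalgebra of $\mf h_{\m C}$, which contains a nonzero elliptic element of $\mf h$. Such a subalgebra is a nonreal point of the projective line of Borel subalgebras. We obtain a nonconstant holomorphic map $\varphi:M\to\m H$, equivariant for the adjoint action of $\Lambda$.

The image $\Gamma'$ of $\Gamma$ in $\PSL_2(\m R)$ normalizes the image of $\Gamma\cap H$, so it is a lattice. The induced map from the smooth locus of $X\setminus D$ to $\m H/\Gamma'$ is algebraic, by the big Picard theorem \cite{Kw} applied on a finite cover. Let $z\in F$ be the pullback of a nonconstant rational function on $\m H/\Gamma'$.

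For $\lambda\in\Lambda$, both $z$ and $\lambda^*z$ are functions of $\varphi$. So $dz\wedge d(\lambda^*z)=0$, and $\lambda^*z$ is algebraic over $K(z)$. Since $G_F$ fixes $z$ and $\Lambda$ accounts for all double cosets, the pencil $K(z)^{alg}$ is stable under $G$. This contradicts Proposition \ref{nopencil}.
\end{proof}

\section{The remaining surfaces}\label{rest}

If $\bar\kappa=1$, the ratios of logarithmic pluricanonical forms of equal weight, on all unramified levels, generate a $G$-stable pencil. So $\bar\kappa\le0$. We need three more results about surfaces.

\begin{fact}\label{surfaces}
\begin{enumerate}
\item {\rm\cite{Ka}} The quasi-Albanese map of a smooth variety with $\bar\kappa=0$ is dominant and has irreducible general fibers.
\item {\rm\cite{Se}} There is an integer $J$ such that every finite group of birational maps of $\m P^2_{\m C}$ has an abelian subgroup of index at most $J$.
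\item {\rm\cite{Gi,Can}} Suppose that an automorphism of a smooth projective surface acts on the N\'eron--Severi group with infinite order and spectral radius one. Then it preserves a fibration of genus one.
\end{enumerate}
\end{fact}

\begin{lem}\label{noforms}
No unramified level has a nonzero logarithmic $1$-form.
\end{lem}

\begin{proof}
Let $W$ be the space of logarithmic $1$-forms on all unramified levels. It is $G$-stable. If its span over $\Omega$ has dimension one, then the nontrivial quasi-Albanese images are curves, and $\{z:dz\in\Omega W\}$ is a $G$-stable pencil.

Suppose that the span has dimension two. Then some $V_F$ has a nonzero logarithmic $2$-form, so $\bar\kappa=0$. By Fact \ref{surfaces}(1), its quasi-Albanese map is a birational morphism to a semiabelian surface $A$. The same holds at every larger unramified level. Hence $W$ is the two-dimensional space of invariant forms of $A$. If $A$ is an extension of an elliptic curve by $\m G_m$, the forms in $W$ with no poles make up a $G$-stable line, which gives a stable pencil. So $A$ is an abelian surface or a torus.

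We claim that every curve $C\subset A$ is ordinary. Suppose that $C$ is not. Take $\bar A=A$ in the abelian case. In the other case, take a smooth toric compactification $\bar A$ whose fixed points avoid $\bar C$. Let $f:X\to\bar A$ be a log smooth compactification of $V_F$, with boundary $D$.

The invariant $2$-form is a section of $K_X+D$. Its order along a curve $E$ is the log discrepancy of $E$ over the pair $(\bar A,\bar A\setminus A)$, lowered by one when $E$ is ordinary. Each component of $f^*\bar C$ has positive log discrepancy. An ordinary component is exceptional over a point of $A$, so its log discrepancy is at least two. Hence the section vanishes on the whole support of $f^*\bar C$. A multiple of $\bar C$ moves, so $\bar\kappa\ge1$. This contradiction proves the claim.

So $\delta$ is regular on $A$. By Lemma \ref{basic}(3), $A$ is a torus, with coordinates $x,y$ say. Let $\mc M=\{h\in\Omega^*:dh/h\in W\}$. This group is $G$-stable, and consists of the monomials in $x,y$ with rational exponents and coefficients in $K^*$. Its linear span is graded by $\mc M/K^*=\m Q^2$.

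The degrees which occur in $\delta h/h$, for $h\in\mc M$, are those which occur in $\delta x/x$ or $\delta y/y$. They form a finite $G$-stable set. Since $x$ has order two, this set has a nonzero element. So a subgroup of finite index in $G$ multiplies some nonconstant monomial by scalars. This contradicts parts (1) and (2) of Lemma \ref{basic}.
\end{proof}

\begin{lem}\label{finite}
The field $\Omega^{nr}$ is a level.
\end{lem}

\begin{proof}
Fix an unramified level $F$. By Lemma \ref{noforms}, every connected finite \'etale cover of $V_F$ has first Betti number zero. A smooth projective model of such a cover has irregularity zero and Kodaira dimension at most zero. So it is rational, or birational to a K3 or an Enriques surface.

Finite groups of automorphisms of K3 surfaces act faithfully on $H^2\cong\m Z^{22}$, so they have bounded order. The same bound holds for Enriques surfaces, by lifting to the K3 cover. Together with Fact \ref{surfaces}(2), this shows that every finite quotient of $\pi_1(V_F)$ has an abelian subgroup of index at most some fixed $J'$.

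The group $\pi_1(V_F)$ is finitely generated, so the intersection $\pi'$ of its subgroups of index at most $J'$ has finite index. The image of $\pi'$ in each finite quotient is abelian, and $\pi'$ has finite abelianization. So the finite quotients have bounded order. Now apply Proposition \ref{space}(2).
\end{proof}

\begin{prop}\label{last}
The group $G$ is compact.
\end{prop}

\begin{proof}
We continue to suppose otherwise. The level $F=\Omega^{nr}$ is $G$-stable, and the image $\bar G$ of $G$ in $\Aut(F/K)$ is infinite. Let $X$ be a model of $F$ as in Proposition \ref{resolution}(2). Let $L$ be the nef part in the Zariski decomposition of $P_X$.

If $L=0$, the support of $P_X$ is empty or negative definite. It can then be contracted in the category of algebraic spaces \cite{Ar}, contrary to Lemma \ref{basic}(3). So $L$ is a nonzero effective nef $\m Q$-divisor. By Proposition \ref{resolution}(2), the nef part of $P_{X'}$ is the pullback of $L$ for every $X'\to X$. Hence $L$, regarded as a compatible system of divisors on all sufficiently high models, is invariant under $\bar G$.

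\emph{On no model is $L$ numerically proportional to the fiber of a fibration.} Otherwise that fiber and its image under any element of $\bar G$ would have intersection number zero on a common model. The fibration would then define a $G$-stable pencil.

Say that a smooth projective model \emph{carries} $L$ if the system is pulled back from it. Morphisms between such models are compositions of contractions of $(-1)$-curves $E$ with $L\cdot E=0$, and any such contraction gives another model carrying $L$.

Two distinct curves $E_1,E_2$ of this kind are disjoint. Indeed, if they met, then $(E_1+E_2)^2\ge0$. By the Hodge index theorem, $E_1+E_2$ would have square zero and be proportional to $L$. It would be a fiber of a ruling, which we have excluded.

So the contractions can be performed in any order, and each model carrying $L$ contracts to a unique minimal one. Any two models are dominated by a third. Hence there is only one minimal model $X_0$ carrying $L$, and $\bar G\subseteq\Aut(X_0)$.

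The automorphisms acting trivially on the N\'eron--Severi group of $X_0$ form an algebraic group. By Lemma \ref{basic}(2), it contains finitely many elements of $\bar G$. Since torsion subgroups of $\mathrm{GL}_n(\m Z)$ are finite, some $\gamma\in\bar G$ acts on the N\'eron--Severi group with infinite order.

Such an element fixes no class of positive square. So $L^2=0$. The form on $L^\perp/L$ is negative definite, so $\gamma$ has spectral radius one. By Fact \ref{surfaces}(3), $\gamma$ fixes the class $\Phi$ of a fiber of a fibration. Then $(L+\Phi)^2=0$, so $L$ is proportional to $\Phi$. This is the final contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The first assertion is Proposition \ref{last}. If $L$ is finitely generated over $K$, then $L^{alg}$ contains boundedly many independent generic points of $Y$. By triviality, its generic points fall into finitely many interalgebraicity classes. Each class is finite by the first assertion.
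\end{proof}

\begin{proof}[Proof of Theorem \ref{indep}]
Irreducibility says that the generic type has Lascar rank one. Lascar and Morley rank agree in order two \cite{FM}, so it is the generic type of a strongly minimal set. This set is trivial by Fact \ref{tri}.

Form $\Omega$ and $G$ from a generic solution $y$, over the given field $K$. By Theorem \ref{main}, $G$ is compact. So $\Omega^G$ is a level contained in all other levels. Any element of $\Omega^G\setminus K$ generates a level, and therefore generates $\Omega^G$. Choose one, and write it as $\rho(y)$.

Two generic solutions are dependent exactly when one is the image of the other under the corresponding group $G$. This happens exactly when they have the same value of $\rho$. Triviality then gives the formula for the transcendence degree.

If generic solutions of two equations are dependent, they define the same field $\Omega$, and so they generate the same core $\Omega^G$. Conversely, an isomorphism of cores produces dependent solutions. A differential automorphism of $\Omega^G$ over $K$ extends to an element of $G$, so it is the identity. This gives the uniqueness.
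\end{proof}

\section{Picard's equation with the variables exchanged}\label{picard}

Equation \eqref{hodo} is obtained from $P_{VI}(0,0,0,\frac12)$, in the unknown $x(t)$, by taking $x$ as the independent variable. The latter equation defines the Manin kernel of the Legendre curve $y^2=x(x-1)(x-t)$; see \cite[Section 7.1]{FN}.

\begin{proof}[Proof of Theorem \ref{example}]
Let $x$ be a generic solution of Picard's equation. Put
\[
\Omega=\m C(t,x,dx/dt)^{alg},\qquad K_1=\m C(t)^{alg},\qquad K_2=\m C(x)^{alg}.
\]
Let $\delta_1=d/dt$ and $\delta_2=\delta_1/\delta_1(x)$. We must study the type $q$ of $t$ over $K_2$ in $(\Omega,\delta_2)$. Manin kernels are orthogonal to the constants, so $\Omega$ has constant field $\m C$.

The torsion sections of the Legendre family give algebraic solution curves which are Zariski dense in the space with coordinates $(t,x,dx/dt)$. Those on which $x$ is not constant give solutions of \eqref{hodo} in $K_2$. So every formula in $q$ has infinitely many solutions in $K_2$, and $q$ is not isolated.

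Let $\mc N\subset\Omega^1_{\Omega/\m C}$ be the plane of forms which vanish on $\delta_1$. The Lie derivative $\mc L=\mc L_{\delta_1}$ acts on $\mc N$, and $\mc L_{\delta_2}=\mc L/\delta_1(x)$ there. Projection identifies $\mc N$ with $\Omega^1_{\Omega/K_i}$ for $i=1,2$. The linearization of the equation of a Manin kernel is the Picard--Fuchs equation. So $\mc N$ is the pullback to $\Omega$ of the Gauss--Manin module of the Legendre curve. Its differential Galois group over $K_1$ is $\mathrm{SL}_2$. By orthogonality to the constants, the same is true over $\Omega$.

\emph{Strong minimality.} An element $b\in\Omega$ of order one over $K_2$ would give a stable line $\Omega\,db$ in $\Omega^1_{\Omega/K_2}$. So every tuple of $\Omega$ outside $K_2$ is interalgebraic with $t$ over $K_2$. By semiminimal analysis \cite{GST}, some such tuple has a type which is minimal or internal to the constants. In the second case that type would be isolated, because $\Omega$ has no new constants \cite{LM}. Then $q$ would be isolated too. So $q$ is minimal, and it is strongly minimal by \cite{FM}.

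\emph{Triviality.} Otherwise, by Fact \ref{tri}, $q$ is nonorthogonal to the Manin kernel of an elliptic curve $A$ over $K_2$ with nonconstant $j$-invariant. A finite-to-finite correspondence between them can be defined using independent realizations of the two generic types as parameters. Both types are finitely satisfiable in $K_2$, so the parameters can be specialized into $K_2$. Thus $\Omega$ contains a generic point of this Manin kernel, and $\mc N$ is also the pullback of the Gauss--Manin module of $A$.

We now have two flat $\m C$-linear connections $\nabla^1$ and $\nabla^2$ on $\mc N$, pulled back from $K_1$ and $K_2$. Both agree with $\mc L$ in the direction $\delta_1$. So their difference $\Theta$ lies in $\mc N\otimes\mathrm{End}(\mc N)$. Contracting the equation $d^{\nabla^1}\Theta+\Theta\wedge\Theta=0$ with $\delta_1$ gives $\mc L\Theta=0$. But $-1\in\mathrm{SL}_2$ acts as $-1$ on the solutions of this module. Hence $\Theta=0$.

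Let $\partial$ be the derivation of $\Omega$ over $\m C$ with $\partial x=1$ which kills $t$ and $dx/dt$. The connection $\nabla^1$ is trivial in the direction $\partial$, and so the same is true of $\nabla^2$. The Picard--Fuchs equation of $A$ therefore has a basis of algebraic solutions, after an extension of constants. This is impossible, since $A$ has infinite monodromy.
\end{proof}

The two ways in which $\omega$-categoricity is now known to fail suggest the following questions.

\begin{ques}
Let $Y$ be trivial and strongly minimal of order three, and suppose that a generic point is interalgebraic with infinitely many others. Must the relations come from the Hecke correspondences of an arithmetic Fuchsian group, as in \cite{FS,CFN}?
\end{ques}

\begin{ques}
Which trivial strongly minimal equations of order two have infinitely many algebraic solutions?
\end{ques}

\end{document}
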